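# Random-cluster dynamics at low temperature on every percolating graph

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the random-cluster Glauber dynamics mixes in optimal time at low temperature on every connected graph on which independent percolation has long-range order. Suppose that, in Bernoulli bond percolation with some parameter $r<1$, each vertex lies in a cluster of linear size with probability bounded away from zero. We show that for every $q\ge1$ and all $p$ above a constant $p_0<1$, the mixing time is $\Theta(m\log m)$, where $m$ is the number of edges. No assumption is made on degrees, volume growth or short cycles. In particular, the result covers all expanders, and all bounded-degree vertex-transitive graphs that are not close to one-dimensional. It gives a near-linear-time exact sampler for the low-temperature Potts model on these graphs. The proof makes no use of graph distance. It tracks disagreements along minimal edge cuts, and bounds the number of such cuts by a percolation argument.

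## 1. Introduction

Let $G=(V,E)$ be a finite graph with $n$ vertices and $m$ edges; loops and parallel edges are allowed. The random-cluster model with parameters $p\in(0,1)$ and $q\ge1$ is the measure on subsets $\omega\subseteq E$ given by

$$\pi_{G,p,q}(\omega)\propto p^{|\omega|}(1-p)^{m-|\omega|}q^{c(\omega)},$$

where $c(\omega)$ counts the components of $(V,\omega)$. For integer $q$, giving each component an independent uniform color produces a sample of the ferromagnetic $q$-state Potts model. Large $p$ corresponds to low temperature.

We study the Glauber dynamics of this model, called the *FK-dynamics*. An edge $e=ab$ is a *cut-edge* of $\omega$ if $a$ and $b$ are not connected in $\omega\setminus\{e\}$. Each step resamples a uniformly random edge $e$. The edge becomes open with probability

$$\hat p:=\frac{p}{p+q(1-p)}$$

if it is a cut-edge, and with probability $p\ge\hat p$ otherwise.

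The main appeal of this chain is that it can be fast at low temperature, where single-spin Potts dynamics is slow. The difficulty in analyzing it is that one update may depend on edges arbitrarily far away. On random regular graphs, Blanca and Gheissari [BG21] overcame this in the tree uniqueness regime by localizing the chain to treelike balls. The low-temperature side on those graphs was treated in [BG23, BGPZ26, Li26, GŠ26].

On general graphs, low temperature is not enough. For integer $q\ge3$ the Potts model is #BIS-hard at all sufficiently low temperatures [GŠVY16], and the FK-dynamics can be exponentially slow there [BG23]. It is therefore natural to ask which feature of a graph makes low temperatures tractable.

Blanca and Gheissari [BG23] proposed that this feature is a *strongly supercritical phase* for independent percolation: a linear-size cluster whose complement has only small components. They deduced rapid mixing from it for bounded-degree graphs that also have at most stretched-exponential volume growth or are locally treelike. This leaves out general graphs with both exponential growth and short cycles, including general expanders.

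We show that percolation alone suffices, and that a weaker form of it will do. Write $\mathbb P_r$ for Bernoulli bond percolation on $G$ with parameter $r$, and $\mathcal C_v$ for the vertex set of the cluster of $v$.

**Theorem 1.1.** *Fix $q\ge1$ and $r,\theta\in(0,1)$. There exists $p_0=p_0(q,r,\theta)<1$ with the following property. If $G$ is connected and*

$$\mathbb P_r\big(|\mathcal C_v|\ge\theta n\big)\ge\theta\qquad\text{for every }v\in V,\tag{1.1}$$

*then for every $p\in[p_0,1)$ the mixing time of the FK-dynamics on $G$ is $\Theta(m\log m)$.*

For bounded-degree graphs, a strongly supercritical phase implies (1.1). Indeed, it places a linear-size cluster within bounded distance of any given vertex with probability at least $1/2$, and opening a ball of bounded radius has constant cost.

When degrees are large, percolation typically sets in at a small value of $r$. The following quantitative version shows that $p$ may then be small too.

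**Theorem 1.2.** *Let $r,\theta\in(0,1)$ and suppose that $\mathbb P_r(u\leftrightarrow v)\ge\theta$ for all $u,v\in V$. Set*

$$\kappa=\frac{21}{\theta}\,\log\Big(\frac1{1-r}\Big)\log\Big(\frac{2}{\theta r}\Big).\tag{1.2}$$

*If $q\ge1$ and $1-\hat p\le e^{-500\kappa}$, then the FK-dynamics on $G$ satisfies*

$$t_{\rm mix}(\varepsilon)=O\big((1+\kappa)\,m\log(2m/\varepsilon)\big),\qquad t_{\rm rel}=O\big((1+\kappa)\,m\big).\tag{1.3}$$

*The implied constants are absolute.*

For fixed $\theta$ and small $r$, the condition reads $\hat p\ge Cr\log(1/r)$. It involves $q$ only through $\hat p$. The hypothesis is preserved when vertices are identified, so the theorem also holds under every random-cluster boundary condition.

Say that $G$ has *edge expansion* $\alpha$ if every set $S$ of at most $n/2$ vertices has at least $\alpha|S|$ boundary edges.

**Corollary 1.3.** *Let $q\ge1$.*

1. *There is an absolute constant $C$ such that, if $G$ has maximum degree $\Delta$ and edge expansion $\alpha$, and $\log\frac1{1-\hat p}\ge \frac{C\log(2\Delta)}{\alpha}$, then $t_{\rm mix}=O\big((1+\frac{\log(2\Delta)}{\alpha})\,m\log(2m)\big)$.*
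2. *Consider a sequence of connected vertex-transitive graphs of bounded degree, with $n\to\infty$ and diameter $O(n^{1-\eta})$ for some $\eta>0$. There is $p_0<1$ such that $t_{\rm mix}=\Theta(n\log n)$ for all $p\in[p_0,1)$.*

To our knowledge, no polynomial bound on the worst-case mixing time was known in this generality for either class when $q>2$.

The next theorem allows the graph to consist of many weakly linked parts. Their number affects the relaxation time, but not the temperature threshold.

**Theorem 1.4.** *Fix $q\ge1$ and $r,\theta\in(0,1)$. There exist $p_1=p_1(q,r,\theta)<1$ and $C=C(r,\theta)$ with the following property. If $G$ is connected, $h\ge1$, and*

$$\mathbb P_r\big(|\mathcal C_v|\ge n/h\big)\ge\theta\qquad\text{for every }v\in V,\tag{1.4}$$

*then $t_{\rm rel}\le Cq^{4h/\theta}m$ for every $p\in[p_1,1)$.*

These bounds have the following algorithmic consequences.

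**Corollary 1.5.** *In the setting of Theorem 1.1, an exact sample from $\pi_{G,p,q}$ can be drawn in expected time $O(m\log^3m)$. In the setting of Theorem 1.4, with $p$ fixed and $h=O(\log n)$, there is a polynomial-time approximate sampler and an FPRAS for the partition function. For integer $q$, the same holds for the Potts model.*

Earlier low-temperature algorithms were designed for particular geometries. These include lattices [BCHPT20], expanders [JKP20, CDF+22], graphs with well-behaved generating sets of cycles [HPR23], and graphs of low threshold rank or high girth [Nar26]. Corollary 1.5 needs only a percolation estimate.

**Corollary 1.6.** *In the setting of Theorem 1.1, with $p$ fixed and $q\ge2$ an integer, the Swendsen–Wang dynamics has relaxation time $O(m)$ and mixing time $O(m^2)$.*

**Remark 1.7.** We do not locate the exact threshold for rapid mixing. On random $\Delta$-regular graphs with integer $q\ge3$, the dynamics is exponentially slow on an interval ending at $\hat p=1/(\Delta-1)$ [CGG+23]. Corollary 1.3(1) gives rapid mixing there for $\hat p\ge C(\log\Delta)/\Delta$. So our condition has the correct dependence on $q$, but it loses a factor of order $\log\Delta$ in this example. We have not been able to remove the corresponding factor $\log(1/r)$ from Theorem 1.2.

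### Proof ideas

The proofs in [BG21, BG23] confine disagreements to balls, which is why they need control of the geometry. We replace balls by *bonds*, that is, minimal edge cuts. An update can create a disagreement only if it lies on an otherwise closed bond that already contains one. By a classical fact about matroids, a chain of overlapping bonds can be replaced by a single bond. Hence one bond accounts for the spread of a disagreement over a whole window of time, and a union bound over sequences of bonds applies.

Tracing the dependence of a spin backwards in time is a standard device [FFG01, LS16]; for the random-cluster model see [GS20, HS22]. Cut counting was used for low-temperature Potts algorithms in [CDF+22].

Our bound on the number of bonds adapts an argument of Easo, Severo and Tassion [EST25], who proved that uniform percolation on an infinite graph gives an exponential bound on the number of minimal cutsets. Lemma 4.1 and the use of disjoint events in Section 4 are theirs. We add a finite-graph version whose exponential rate, of order $r\log(1/r)$, vanishes as $r\to0$.

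### Organization of paper

Section 2 collects preliminaries, and Section 3 states the two main intermediate results. Section 4 bounds the number of bonds. Section 5 proves the upper bounds of Theorems 1.1 and 1.2. Section 6 proves Theorem 1.4 and the corollaries, and Section 7 proves the matching lower bound.

## 2. Preliminaries

### 2.1. Percolation and the random-cluster model

We write $u\leftrightarrow X$ if an open path joins $u$ to the vertex set $X$. We will use Harris's inequality: increasing events are positively correlated under $\mathbb P_r$. For $q\ge1$, the measure $\pi_{G,p,q}$ stochastically dominates $\mathbb P_{\hat p}$. See [Gri06] for both facts.

### 2.2. Bonds

Let $G$ be connected. A *bond* is the set of edges between the two parts of a partition $V=A\sqcup D$ in which both parts are nonempty and induce connected subgraphs. Loops belong to no bond.

**Lemma 2.1.** *Let $e=ab$ be an edge, and let $C$ be a connected vertex set with $a\in C$ and $b\notin C$. Let $D$ be the vertex set of the component of $b$ in $G-C$. Then the edges leaving $D$ form a bond containing $e$, and each of them ends in $C$.*

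*Proof.* Edges leaving $D$ end in $C$ by the definition of $D$, and $e$ is one of them. Since $G$ is connected, every other component of $G-C$ is adjacent to $C$. So $V\setminus D$ is connected. ∎

**Fact 2.2** (Whitney). *Let $F\subseteq E$. For $e,f\in F$, write $e\sim_Ff$ if $e=f$ or some bond contained in $F$ contains both $e$ and $f$. Then $\sim_F$ is an equivalence relation.*

The bonds contained in $F$ are the circuits of the bond matroid of $G$ restricted to $F$. Fact 2.2 is the statement that, in any matroid, lying on a common circuit is transitive on distinct elements; see [Oxl11, §4.1].

### 2.3. Markov chain mixing times

Let $P$ be the transition matrix of the FK-dynamics and $\pi=\pi_{G,p,q}$. We define

$$t_{\rm mix}(\varepsilon)=\min\{t:\max_\omega\|P^t(\omega,\cdot)-\pi\|_{\rm TV}\le\varepsilon\},\qquad t_{\rm mix}=t_{\rm mix}(1/4).$$

The matrix $P$ is reversible and has nonnegative spectrum. Its relaxation time $t_{\rm rel}$ is the inverse of its spectral gap. Equivalently, it is the least constant such that $\operatorname{Var}_\pi(f)\le t_{\rm rel}\,\mathcal E(f,f)$ for all $f$, where

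$$\mathcal E(f,f)=\frac12\sum_{\omega,\omega'}\pi(\omega)P(\omega,\omega')\big(f(\omega)-f(\omega')\big)^2.$$

We have $t_{\rm mix}(\varepsilon)\le \lceil t_{\rm rel}\log(1/(\varepsilon\pi_{\min}))\rceil$; see [LP17].

*A grand coupling.* Give each edge an independent rate-one Poisson clock, and attach to each ring an independent uniform mark $U\in[0,1]$. When $e$ rings, set it open if and only if either $e$ is a cut-edge and $U\le\hat p$, or $e$ is not a cut-edge and $U\le p$.

This constructs the continuous-time chain, with generator $m(P-I)$, from all initial states at once. Observing it after each ring gives the discrete-time chain. The coupling preserves inclusion of configurations.

## 3. Extended proof sketch

The proof has two independent stages. They are linked by the following condition on a connected graph $G$ and a number $\kappa>0$:

$$\sum_{B\ni e}|B|\,e^{-\kappa|B|}\le\frac14\qquad\text{for every }e\in E.\tag{3.1}$$

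The sum is over the bonds containing $e$.

**Stage I.** The first stage concerns only Bernoulli percolation. To each bond $B\ni e$ we associate an event, of probability at least exponentially small in $|B|$, on which $B$ can be read off from the cluster of one endpoint of $e$. These events are disjoint, which limits the number of bonds.

**Proposition 3.1.** *If $\mathbb P_r(u\leftrightarrow v)\ge\theta$ for all $u,v\in V$, then (3.1) holds with $\kappa$ given by (1.2).*

**Stage II.** The second stage concerns only the dynamics. We cut time into windows of fixed length. In each window, some edges are open in all copies of the chain because of their own marks. A disagreement survives a window only if its edge is not updated, or if there is a bond through it avoiding all of those edges.

**Theorem 3.2.** *Suppose that $G$ is connected and satisfies (3.1). If $q\ge1$ and $1-\hat p\le e^{-500\kappa}$, then (1.3) holds.*

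## 4. Percolation limits the number of small bonds

We begin with the chaining lemma of [EST25].

**Lemma 4.1.** *Let $H$ be a finite connected graph, let $x_1$ be a vertex of $H$, and let $r,\theta\in(0,1)$. There is a set $X=\{x_1,\dots,x_k\}$ of distinct vertices such that, under $\mathbb P_r$ on $H$:*

1. *$\mathbb P_r(x_i\leftrightarrow\{x_1,\dots,x_{i-1}\})<\theta/2$ for $2\le i\le k$;*
2. *$\mathbb P_r(u\leftrightarrow X)\ge\theta/2$ for every vertex $u$;*
3. *all of $X$ lies in one cluster with probability at least $(r\theta/2)^{k-1}$.*

*Proof.* Given $X_i=\{x_1,\dots,x_i\}$, let $W$ be the set of vertices $u$ with $\mathbb P_r(u\leftrightarrow X_i)\ge\theta/2$. Note that $W\supseteq X_i$. If $W$ contains every vertex, stop. Otherwise some edge joins a vertex of $W$ to a vertex outside $W$; call the latter $x_{i+1}$. By Harris's inequality,

$$r\theta/2\le\mathbb P_r(x_{i+1}\leftrightarrow X_i)<\theta/2.$$

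The procedure terminates, and items 1 and 2 hold by construction. Item 3 follows by applying Harris's inequality to the events $\{x_{i+1}\leftrightarrow X_i\}$. ∎

***Proof of Proposition 3.1.*** The hypothesis implies that $G$ is connected. Put

$$\lambda=\log\frac1{1-r}\ge r,\qquad \ell=\log\frac2{\theta r}\ge\log2,\qquad \kappa_0=\frac{7\lambda\ell}{\theta}=\frac\kappa3.$$

Let $M=\lceil(2/\theta)\log(2/r)\rceil$, and define $s$ by $1-s=(1-r)^M$. Then $\mathbb P_s$ is the law of the union of $M$ independent samples of $\mathbb P_r$.

Fix an edge $e=ab$. For a bond $B\ni e$, let $A$ be its side containing $a$, and let $L\subseteq A$ be the set of endpoints of edges of $B$ in $A$. Define the event

$$\mathcal A_B=\{\text{all edges of $B$ are closed, and every vertex of $L$ is connected to $a$ within }G[A]\}.$$

*The events $\mathcal A_B$ are disjoint.* On $\mathcal A_B$ we have $L\subseteq\mathcal C_a\subseteq A$. The set $V\setminus A$ is connected and contains $b$, and every edge leaving it ends in $L$. So $V\setminus A$ is the component of $b$ in $G-\mathcal C_a$. The configuration therefore determines $B$.

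*A lower bound on $\mathbb P_s(\mathcal A_B)$.* Apply Lemma 4.1 to $H=G[A]$ with $x_1=a$. We first bound $k=|X|$.

Under $\mathbb P_r$ on $G$, call $x_i$ *new* if its cluster in $G[A]$ is incident to an open edge of $B$ and contains none of $x_1,\dots,x_{i-1}$. Any open path from $x_i$ to $b$ must leave $A$ through $B$, so the first requirement has probability at least $\theta$. By item 1 of Lemma 4.1, $x_i$ is new with probability at least $\theta/2$.

Distinct new vertices have distinct clusters in $G[A]$, and each edge of $B$ has exactly one endpoint in $A$. So the number of new vertices is at most the number of open edges of $B$. Taking expectations gives

$$k\le 2r|B|/\theta.\tag{4.1}$$

By item 3 and (4.1), the $\mathbb P_s$-probability that $X$ is connected within $G[A]$ is at least $\exp(-2r\ell|B|/\theta)$. By item 2, applied to each of the $M$ independent samples, every $u\in L$ satisfies

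$$\mathbb P_s\big(u\leftrightarrow X\text{ within }G[A]\big)\ge1-(1-\theta/2)^M\ge1-r/2\ge e^{-r}.$$

We now use Harris's inequality in $G[A]$, the bound $|L|\le|B|$, and the independence of the edges of $B$ from those of $G[A]$. This gives

$$\mathbb P_s(\mathcal A_B)\ge\exp\Big(-|B|\Big(M\lambda+\frac{2r\ell}\theta+r\Big)\Big)\ge\exp\Big(-|B|\,\lambda\Big(\frac{4\ell}\theta+2\Big)\Big)\ge e^{-\kappa_0|B|}.$$

The second inequality uses $M\le2\ell/\theta+1$ and $r\le\lambda$. The third uses $2\le3\log2\le3\ell/\theta$. By disjointness,

$$\sum_{B\ni e}e^{-\kappa_0|B|}\le1.\tag{4.2}$$

*Conclusion.* Every bond $B\ni e$ satisfies $\theta\le\mathbb P_r(a\leftrightarrow b)\le r|B|$. Hence $\kappa_0|B|\ge7\ell$, and so

$$e^{-\kappa_0|B|}\le(\theta r/2)^7\le r/128.$$

Also $|B|e^{-\kappa_0|B|}\le1/\kappa_0\le1/r$. Multiplying these two bounds gives $|B|e^{-2\kappa_0|B|}\le1/128$. Together with (4.2), this proves (3.1) with $\kappa=3\kappa_0$. ∎

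## 5. Proof of fast mixing

In Sections 5.1–5.3 we assume the hypotheses of Theorem 3.2 and use the grand coupling of Section 2.3.

### 5.1. Protected edges

Set

$$K=500\kappa,\qquad \sigma=1-e^{-K}\le\hat p,\qquad T=\max\{4,K\},\qquad I_j=(jT,(j+1)T].$$

Call a ring *safe* if its mark is at most $\sigma$. A safe ring opens its edge in every copy of the chain.

**Definition 5.1.** For $j\ge1$, an edge is *$j$-protected* if it rings in $I_{j-1}$, its last ring in $I_{j-1}$ is safe, and all of its rings in $I_j$ are safe. Let $F_j$ be the set of edges that are not $j$-protected.

A $j$-protected edge is open in every copy throughout $[jT,(j+1)T]$. The set $F_j$ depends only on the rings in $I_{j-1}\cup I_j$ and their marks.

**Lemma 5.2.** *Each edge belongs to $F_j$ independently, with a probability $\delta\le e^{-2\kappa}$.*

*Proof.* Different edges have independent clocks and marks, and

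$$1-\delta=(1-e^{-T})\,\sigma\,e^{-(1-\sigma)T}.$$

If $K\le4$, then $T=4$, and $\sigma\ge(1-e^{-4})K/4$ by concavity. Thus

$$1-\delta\ge(1-e^{-4})^2e^{-4}K/4\ge K/250,$$

and $\delta\le e^{-K/250}=e^{-2\kappa}$. If $K>4$, then $T=K$, and a union bound gives

$$\delta\le(K+2)e^{-K}\le e^{-K/2}\le e^{-2\kappa}.\qquad∎$$

### 5.2. One bond accounts for a whole window

Let $(X_t)$ and $(Y_t)$ be any two copies of the chain, and let $D_t$ be the set of edges on which they differ at time $t$.

**Lemma 5.3.** *Let $j\ge1$ and $e\in D_{(j+1)T}$. At least one of the following holds:*

1. *$e$ does not ring in $I_j$, and $e\in D_{jT}$;*
2. *some bond $B\subseteq F_j$ contains $e$ and an edge of $D_{jT}$.*

*Proof.* Write $F=F_j$. Protected edges are open in both copies, so $D_t\subseteq F$ for all $t\in[jT,(j+1)T]$.

Suppose that an edge $g=ab$ rings at a time $t\in I_j$, and that $g\in D_t$. Then $g$ is a cut-edge in exactly one of $X_{t-}$ and $Y_{t-}$, say in $X_{t-}$.

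Apply Lemma 2.1 to the cluster of $a$ in $X_{t-}\setminus\{g\}$. We obtain a bond $B\ni g$ whose other edges are all closed in $X_{t-}$. Those edges are not protected, and $g\in D_t\subseteq F$. Hence $B\subseteq F$.

There is a path from $a$ to $b$ in $Y_{t-}\setminus\{g\}$. It crosses $B$ at some edge $f\ne g$, which is open in $Y_{t-}$ and closed in $X_{t-}$. We have shown:

$$\text{some bond }B\subseteq F\text{ contains }g\text{ and an edge of }D_{t-}.\tag{5.1}$$

By induction over the rings in $I_j$, (5.1) and Fact 2.2 imply that every edge of $D_{(j+1)T}$ is $\sim_F$-equivalent to an edge of $D_{jT}$.

If $e$ does not ring in $I_j$, then item 1 holds. Otherwise, choose $f\in D_{jT}$ with $e\sim_Ff$. If $f\ne e$, item 2 holds by the definition of $\sim_F$. If $f=e$, item 2 holds with the bond given by (5.1) at the last ring of $e$ in $I_j$. ∎

### 5.3. Proof of Theorem 3.2

Fix $J\ge1$ and an edge $e$. Suppose that some two copies differ at $e$ at time $(J+1)T$. Apply Lemma 5.3 for $j=J,J-1,\dots,1$. We obtain edges $e=e_J,e_{J-1},\dots,e_0$ such that, for each $1\le j\le J$, one of the following occurs:

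- an *idle step*: $e_{j-1}=e_j$, and this edge does not ring in $I_j$;
- a *bond step*: some bond $B_j$ contains $e_j$ and $e_{j-1}$, and $B_j\subseteq F_j$.

Fix a choice of the edges, the step types and the bonds. Let $\mathcal W_j$ be the event required at step $j$. Its probability is $e^{-T}$ for an idle step and $\delta^{|B_j|}$ for a bond step.

The event $\mathcal W_j$ depends only on the rings and marks in $I_{j-1}\cup I_j$. So the events with $j$ even are independent, and so are those with $j$ odd. Therefore

$$\mathbb P\Big(\bigcap_{j=1}^J\mathcal W_j\Big)\le\min\Big\{\prod_{j\text{ even}}\mathbb P(\mathcal W_j),\prod_{j\text{ odd}}\mathbb P(\mathcal W_j)\Big\}\le\prod_{j=1}^J\mathbb P(\mathcal W_j)^{1/2}.$$

Now sum over all choices, one step at a time. Given $e_j$ and $B_j$, there are at most $|B_j|$ choices of $e_{j-1}$. By Lemma 5.2, (3.1) and $T\ge4$, each step contributes a factor of at most

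$$e^{-T/2}+\max_{f\in E}\sum_{B\ni f}|B|\,\delta^{|B|/2}\le\frac14+\frac14=\frac12.$$

The events $\mathcal W_j$ do not depend on the initial states. A union bound over $e$ thus gives

$$\mathbb P\big(\text{some two copies differ at time }(J+1)T\big)\le m2^{-J}.\tag{5.2}$$

To pass to discrete time, take $J=\lceil\log_2(2m/\varepsilon)\rceil$ and $t=(J+1)T$. The number of rings by time $t$ is Poisson with mean $mt$. It exceeds $2mt$ with probability at most $e^{-mt/3}\le2^{-J}\le\varepsilon/2$. Hence all copies of the discrete-time chain agree after $\lceil2mt\rceil$ steps, except with probability $\varepsilon$. Since $T=O(1+\kappa)$, this proves the first bound in (1.3).

Finally, let $\varphi$ be an eigenfunction of $P$ with eigenvalue $1-\gamma<1$, and let $\operatorname{osc}\varphi=\max\varphi-\min\varphi>0$. By (5.2),

$$e^{-m\gamma(J+1)T}\operatorname{osc}\varphi\le m2^{-J}\operatorname{osc}\varphi\qquad\text{for all }J.$$

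Letting $J\to\infty$ gives $m\gamma T\ge\log2$. Thus $t_{\rm rel}\le mT/\log2$. ∎

### 5.4. Proofs of Theorem 1.2 and of the upper bound in Theorem 1.1

Theorem 1.2 follows from Proposition 3.1 and Theorem 3.2. For Theorems 1.1 and 1.4 we need one more observation.

**Lemma 5.4.** *Suppose that $G$ is connected and satisfies (1.4). Then the set $X$ given by Lemma 4.1 with $H=G$ has $|X|\le2h/\theta$.*

*Proof.* For each $i$, with probability at least $\theta/2$, the cluster of $x_i$ has at least $n/h$ vertices and contains no earlier $x_j$. Such clusters are disjoint, so there are at most $h$ of them. Take expectations. ∎

Under (1.1) we may take $h=1/\theta$. Items 2 and 3 of Lemma 4.1 and Harris's inequality then give

$$\mathbb P_r(u\leftrightarrow v)\ge\theta':=(\theta/2)^2(r\theta/2)^{2/\theta^2}\qquad\text{for all }u,v\in V.$$

Let $\kappa$ be given by (1.2) with $\theta'$ in place of $\theta$. Since $\hat p$ increases to $1$ with $p$, we can choose $p_0<1$ such that $1-\hat p\le\min\{1/2,e^{-500\kappa}\}$ for all $p\ge p_0$. Theorem 1.2 gives $t_{\rm mix}=O(m\log m)$ and $t_{\rm rel}=O(m)$, with constants depending only on $r$ and $\theta$. ∎

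## 6. Expanders, bottlenecks and algorithms

***Proof of Corollary 1.3.*** For item 1, recall that at most $(e\Delta)^k$ connected vertex sets of size $k$ contain a given vertex [BCKL13]. The smaller side of a bond through a given edge is a connected set containing one of its two endpoints. If that side has $k$ vertices, then $\alpha k\le|B|\le\Delta k$.

With $\kappa=\alpha^{-1}\log(16e\Delta^2)$, the sum in (3.1) is therefore at most

$$2\sum_{k\ge1}(e\Delta)^k\,\Delta k\,e^{-\kappa\alpha k}=2\Delta\sum_{k\ge1}k(16\Delta)^{-k}\le\frac14.$$

Now apply Theorem 3.2.

For item 2, we use a theorem of Hutchcroft and Tointon [HT21]. For any such sequence there is $r<1$ at which percolation has a cluster of at least $n/2$ vertices with probability tending to one. By transitivity, for large $n$ each vertex lies in such a cluster with probability at least $1/4$. So (1.1) holds with $\theta=1/4$, and Theorem 1.1 applies. ∎

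***Proof of Theorem 1.4.*** Let $X$ be as in Lemma 5.4, and let $G'$ be obtained from $G$ by identifying the vertices of $X$. By item 2 of Lemma 4.1 and Harris's inequality, any two vertices of $G'$ are connected with $\mathbb P_r$-probability at least $\theta^2/4$. Theorem 1.2 gives $p_1(q,r,\theta)<1$ such that the FK-dynamics on $G'$ has relaxation time at most $C(r,\theta)m$ for all $p\ge p_1$.

We compare the two chains as in [BGV20]. Identifying $X$ lowers $c(\omega)$ by between $0$ and $|X|$. So the measures $\pi$ on $G$ and $\pi'$ on $G'$ agree pointwise up to a factor $q^{|X|}$.

If $\omega$ and $\omega'$ differ in one edge, then

$$\pi(\omega)P(\omega,\omega')=\frac1m\cdot\frac{\pi(\omega)\pi(\omega')}{\pi(\omega)+\pi(\omega')}.$$

The right side is increasing in each of the two masses and homogeneous of degree one. So the Dirichlet forms also agree up to a factor $q^{|X|}$. The same holds for the variances, since $\operatorname{Var}_\pi(f)=\min_c\mathbb E_\pi(f-c)^2$. Hence the relaxation times differ by a factor of at most $q^{2|X|}\le q^{4h/\theta}$. ∎

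***Proof of Corollary 1.5.*** The grand coupling is monotone, and by Section 5.3 it coalesces in $O(m\log m)$ expected steps. Coupling from the past [PW96] therefore returns an exact sample after $O(m\log m)$ expected steps. Each step takes amortized time $O(\log^2m)$ using dynamic connectivity [HLT01].

In the setting of Theorem 1.4 with $h=O(\log n)$, we have $\pi_{\min}\ge\min\{p,1-p\}^mq^{-n}$. So the mixing time is polynomial.

For counting, write $w=p/(1-p)$ and $Z(w)=\sum_\omega w^{|\omega|}q^{c(\omega)}$. Let $w_i=w(1+1/m)^i$, and let $N$ be the first index with $w_N\ge2qm$. Theorem 1.4 gives a polynomial-time sampler at every $w_i$ with $i\le N$.

The ratio $Z(w_i)/Z(w_{i+1})$ is the expectation, at parameter $w_{i+1}$, of $(1+1/m)^{-|\omega|}\in[1/e,1]$. At $w_N$, the all-open configuration has probability $qw_N^m/Z(w_N)$. This is at least $\hat p^{\,m}\ge1/2$, with $\hat p$ evaluated at $w_N$.

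Each of these polynomially many quantities can be estimated to relative accuracy $\eta$ from $\operatorname{poly}(m/\eta)$ samples. Together they determine $Z(w)$. For integer $q$, $Z(w)$ is the Potts partition function, and coloring the clusters of a sample gives a Potts sample. ∎

***Proof of Corollary 1.6.*** Ullrich [Ull14] showed that the spectral gap of the Swendsen–Wang dynamics is at least that of the single-bond dynamics. The transition probabilities of the latter between distinct states are at least $1/(2q)$ times those of the FK-dynamics. The relaxation time is therefore $O(m)$. The logarithm of the smallest Potts probability is $-O(m)$, which gives the mixing bound. ∎

## 7. Matching lower bound on the mixing time

***Proof of Theorem 1.1: lower bound.*** Recall from Section 5.4 that $\hat p\ge1/2$ and $t_{\rm rel}=O(m)$. The function $f(\omega)=|\omega|$ has $\mathcal E(f,f)\le1/2$, so $\operatorname{Var}_\pi(|\omega|)=O(m)$. Writing $\mu=\mathbb E_\pi|\omega|$, Chebyshev's inequality gives

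$$\pi\big(\big||\omega|-\mu\big|\ge m^{2/3}\big)=o(1).\tag{7.1}$$

Run the discrete-time chain $X_t$ from the empty configuration, and run $Y_t$ from $Y_0\sim\pi$, under the grand coupling. Then $X_t\subseteq Y_t$ for all $t$.

Take $t=\lfloor(m/8)\log m\rfloor$. Let $N_t$ be the number of edges that are open in $Y_0$ and are not selected in the first $t$ steps. These edges are open in $Y_t$ and closed in $X_t$, so

$$|X_t|\le|Y_t|-N_t.$$

Since $\pi$ dominates $\mathbb P_{1/2}$, we have $|Y_0|\ge m/3$ with probability $1-o(1)$. Given $Y_0$, the variable $N_t$ is a sum of $|Y_0|$ pairwise negatively correlated indicators. Each has mean

$$(1-1/m)^t\ge e^{-2t/m}\ge m^{-1/4}.$$

By Chebyshev's inequality, $N_t\ge m^{3/4}/4$ with probability $1-o(1)$.

Applying (7.1) to $Y_t\sim\pi$, we conclude that $|X_t|\le\mu-m^{2/3}$ with probability $1-o(1)$. By (7.1) again, this event has $\pi$-probability $o(1)$. Hence $t_{\rm mix}>t$ for all large $m$. ∎
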